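\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=23cm]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\No}{N^\circ}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\da}{\partial_\alpha}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{prop}{Proposition}[section]
\newtheorem{df}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{question}[prop]{Question}

\begin{document}

\title{The ending lamination theorem for hyperbolic manifolds with particles}
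\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the complete hyperbolic metrics on the product of a closed surface by a
line which have ``particles'', that is, cone singularities of angles less than $\pi$
joining the two ends. Degenerate ends and cusps are allowed. Such a metric is
determined by its angles and its end invariants, and every admissible pair of end
invariants occurs. This answers a question of Lecuire and Schlenker, who treated the
quasifuchsian case.

We show that the angles can be changed at will by a bilipschitz deformation, with a
constant that depends on the range of the angles but not on the topology. For
manifolds of finite type the deformation can be chosen to fix the conformal boundary,
and its result is then unique. The main tool is a stability theorem for almost
hyperbolic metrics with no assumption on the volume or on an integral of the curvature.

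\begin{center}{\bf R\'esum\'e}\end{center}

Nous classifions par leurs invariants de bouts les m\'etriques hyperboliques
compl\`etes \`a particules d'angles inf\'erieurs \`a $\pi$ sur le produit d'une
surface ferm\'ee par une droite. La preuve repose sur une d\'eformation
uniform\'ement bilipschitzienne qui modifie les angles en pr\'eservant le bord conforme.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Hyperbolic manifolds with particles}

\paragraph{Kleinian surface groups.}
Let $S$ be a closed oriented surface of genus at least $2$. The complete hyperbolic
metrics on $S\times\R$ are classified. The quasifuchsian ones are parameterized by
their two conformal structures at infinity \cite{Be}. In general an end can also
contain cusps and degenerate parts, and the latter are described by laminations
\cite{Bo}. Thurston's Ending Lamination Conjecture, proved by Minsky and by Brock,
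Canary and Minsky \cite{Mi,BCM}, states that these \emph{end invariants} determine the
metric.

\paragraph{Particles.}
Let $\HH^3_\theta$ be the completion of the metric
$$dr^2+\sinh^2 r\,d\alpha^2+\cosh^2 r\,dz^2,\qquad r>0,\ \alpha\in\R/\theta\Z,\ z\in\R .$$
A ball centered on its axis $\{r=0\}$ is called a \emph{standard ball} of angle $\theta$.

\begin{df}
A {\bf hyperbolic manifold with particles} is a connected, oriented, complete
3-manifold $N$, locally modeled on spaces $\HH^3_\theta$ with $\theta\in(0,\pi)$, whose
singular locus $\Sigma$ is a non-empty union of properly embedded lines. It is of
{\bf finite type} if there are finitely many lines and the fundamental group of
$\No=N\setminus\Sigma$ is finitely generated. A {\bf turnover} is an embedded sphere
meeting $\Sigma$ transversally in exactly three points.
\end{df}

From now on $S$ has arbitrary genus and carries a set $x=\{x_1,\dots,x_{n_0}\}$ of
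marked points, with $n_0\geq1$, and $n_0\geq4$ if $S$ is a sphere. For
$\theta\in(0,\pi)^{n_0}$ we call $\cK_\theta$ the set of complete hyperbolic metrics on
$S\times\R$ with particles $\{x_i\}\times\R$ of angles $\theta_i$. Two of them are
identified if they differ by an orientation-preserving isometry inducing an inner
automorphism of $\pi_1(S\setminus x)$. These manifolds contain no turnover: a sphere
either meets each particle an even number of times, or is homologous to $S$, in which
case $S$ is a sphere and all particles are met.

Lecuire and Schlenker \cite{LS}, using the local rigidity proved by Moroianu and
Schlenker \cite{MS}, extended the Bers theorem to the quasifuchsian elements of
$\cK_\theta$. They asked in \cite[Section 7.1]{LS} whether the Ending Lamination
Conjecture extends as well. We prove that it does.

\subsection{The end invariants}

An \emph{end datum} on $(S,x)$ consists of a possibly empty multicurve $P$ in
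$S\setminus x$ and, for each component $R$ of $S\setminus P$, one of the following:
\begin{itemize}
\item a point in the Teichm\"uller space of the punctured surface $R\setminus x$,
\item a minimal lamination filling $R\setminus x$ which carries a transverse measure.
\end{itemize}
The curves of $P$ are essential, non-peripheral and pairwise non-isotopic. A pair of
end data is \emph{admissible} if no curve or lamination occurs in both.

To attach such a pair to $N\in\cK_\theta$ we use, as in \cite{LS}, a negatively curved
branched cover. Choose $q\geq3$ with $q\theta_i\geq2\pi$ for all $i$, and a finite
regular cover $\bar S\to S$ branched to order $q$ over each $x_i$. The usual definition
can be read in the locally CAT$(-1)$ space $\bar N=\bar S\times\R$. The multicurve
$P_+$ consists of the simple closed curves having arbitrarily short representatives
that exit the upper end. A component $R$ of $\bar S\setminus P_+$ either marks an upper
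component of the conformal boundary (defined in Section \ref{ssc:conformal}), or
carries a unique filling lamination which is a limit of simple closed curves with
representatives of bounded length exiting the upper end. These data descend to an end
datum $\nu_+$ on $(S,x)$, and the lower end gives $\nu_-$.

\begin{thm}\label{tm:elt}
For every $\theta\in(0,\pi)^{n_0}$ the end invariants $(\nu_-,\nu_+)$ are well defined
and independent of the cover. They define a bijection from $\cK_\theta$ to the set of
admissible pairs of end data.
\end{thm}

We use the non-singular theorem of \cite{BCM} and do not give a new proof of it. The
point is that the holonomy of a manifold with particles is in general not discrete, so
that the theory of Kleinian groups does not apply to it.

\subsection{Changing the cone angles}

Theorem \ref{tm:elt} comes from two statements which hold for general topology.

\begin{thm}\label{tm:angles}
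For each $\mu\in(0,1)$ there is a constant $K$ as follows. Let $N$ be a hyperbolic
manifold with particles, without turnover, with angles in $[\mu,\pi-\mu]$. Assign to
each particle a new angle in this interval. There is a hyperbolic manifold with
particles $N'$ having the new angles, and a $K$-bilipschitz homeomorphism
$(N,\Sigma)\to(N',\Sigma')$. If $N$ is of finite type, the homeomorphism can be chosen
conformal at infinity.
\end{thm}

\begin{thm}\label{tm:rigidity}
Let $N,N^*$ be hyperbolic manifolds with particles, of finite type and without
turnover. Let $\Phi:(N,\Sigma)\to(N^*,\Sigma^*)$ be an orientation-preserving
bilipschitz homeomorphism which preserves the angles and is conformal at infinity. Then
there is an isometry $N\to N^*$. Given $q\geq3$, it can be chosen to induce the same
outer isomorphism as $\Phi$ on the quotient of $\pi_1(\No)$ by the $q$-th powers of the
meridians.
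\end{thm}

The first part of Theorem \ref{tm:angles} needs no finiteness assumption, and $K$
depends neither on the genus nor on the number of particles. Theorem \ref{tm:rigidity}
is the analog with particles of Sullivan's rigidity theorem \cite{Su}. Together they
show that the deformation space of a manifold of finite type without turnover does not
depend on the angles. For angles $2\pi/q$ it is a space of Kleinian groups with torsion.

\paragraph{Earlier results.}
Cone deformations were developed by Hodgson and Kerckhoff \cite{HK}. Kojima \cite{Ko}
proved global rigidity for closed cone-manifolds with angles at most $\pi$ by
decreasing the angles until a classical rigidity theorem applies, and we follow this
general plan. Bilipschitz estimates along cone deformations are due to Brock and
Bromberg \cite{BB1,BB2}, and to Futer, Purcell and Schleimer \cite{FPS}. They concern
closed singular curves and depend on their total length. A particle has infinite
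length, and in a degenerate end it does not escape from the convex core. Changing its
angle is then not an $L^2$ deformation.

\subsection{Almost hyperbolic metrics}

\begin{df}\label{df:almost}
Let $N$ be a connected oriented 3-manifold with a complete metric $g$, smooth outside a
possibly empty closed 1-submanifold $\Sigma$. We call $g$
{\bf $(\mu,\eps)$-almost hyperbolic} if:
\begin{enumerate}
\item[(a)] each point of $\Sigma$ is the center of a standard ball of radius $\mu$ and
angle in $[\mu,\pi-\mu]$,
\item[(b)] the difference between the curvature tensor and the tensor of constant
curvature $-1$ is bounded by $\eps$, together with its first five covariant derivatives,
\item[(c)] this difference vanishes wherever the injectivity radius of $\No$ is not in
$[\mu,1/\mu]$.
\end{enumerate}
\end{df}

\begin{thm}\label{tm:stability}
For each $\mu\in(0,1)$ there are $\eps_0,C>0$ such that, if $g$ is $(\mu,\eps)$-almost
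hyperbolic and $\eps\leq\eps_0$, there is a complete hyperbolic metric $g'$ with the
same singular locus and angles, and $(1-C\eps)g\leq g'\leq(1+C\eps)g$.
\end{thm}

For $\Sigma=\emptyset$, the closest results are those of Tian \cite{Ti} and of
Hamenst\"adt and J\"ackel \cite{HJ}. They assume that the volume is finite and that the
curvature error is small in a global or weighted $L^2$ norm. In \cite{HJ} the weight is
$e^{-(2-\delta)\dist}$ with $\delta>0$, which falls short of the volume growth of
$\HH^3$. Examples in \cite{HJ} show that the thin part requires some hypothesis, such
as (c).

\subsection{Outline of the proofs}

\paragraph{The linear estimate.}
We describe a hyperbolic metric by a flat connection. The linearized problem satisfies
an energy inequality for all weights decaying at most like $e^{-2\dist}$, which is
exactly the critical rate. The inequality is a first order form of the Weitzenb\"ock
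formula of \cite{MM,HK}, and the use of exponential weights follows \cite{Ti,HJ}. Two
further steps give a uniform bound. First, the critical weight is integrable, with a
universal bound, on the region where the injectivity radius is bounded above and below,
because minimizing geodesics are lost there at a definite rate. This is related to
McMullen's inflexibility \cite{Mc}. Second, a sum of critical weights with different
centers is strictly subcritical on that region.

\paragraph{The non-linear problem.}
The quadratic terms are not confined to that region, so we cannot use the implicit
function theorem. We deform instead in steps of size $\eta$, add a mass $\eta$ to the
linear operator to absorb the quadratic terms, and let $\eta\to0$.

\paragraph{What follows.}
Sections \ref{se:complex} to \ref{se:deform} prove Theorem \ref{tm:stability}.
Theorems \ref{tm:angles}, \ref{tm:rigidity} and \ref{tm:elt} are proved in Sections
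\ref{se:angles}, \ref{se:rigidity} and \ref{se:ends}. Section \ref{se:questions}
contains some remarks and questions.

\section{The deformation complex}\label{se:complex}

\subsection{Notations}

In Sections \ref{se:complex} to \ref{se:deform}, $g$ is $(\mu,\eps)$-almost hyperbolic.
The letters $C,c$ denote positive constants depending only on $\mu$. The number
$\kappa\geq\eps$ is small in terms of $\mu$, and $C,c$ do not depend on it. We write
$r=\dist(\cdot,\Sigma)$, $\rho=\mu/8$, and $\iota$ for the injectivity radius of $\No$.
Since the curvature is negative, $\iota$ is $1$-Lipschitz. The Laplacian is
$\Delta=\operatorname{tr}\Hess$.

Minimizing segments between regular points avoid $\Sigma$, so the Bishop--Gromov and
Hessian comparison theorems hold. With \cite{CGT}, this bounds $\iota$ from below at
any point which is at a definite distance from $\Sigma$ and at bounded distance from
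$\Sigma$ or from a point where $\iota$ is bounded below. Set
$$V(y)=\operatorname{vol}B(y,1),\qquad [u]_y^2=\frac1{V(y)}\int_{B(y,1)}|u|^2,
\qquad [u]=\sup_y\,[u]_y .$$
Away from $\Sigma$, the fibers of $\exp_y$ on a small ball of fixed radius have at most
$C/V(y)$ points. So $C[u]_y$ bounds the $L^2$ norm of the lift of $u$ to that ball, even
in the thin part.

The tube $\{r<4\rho\}$ carries the rotations generated by $\da$. Let $\Av$ be the
average over them. A rotation-invariant tensor can be \emph{unwrapped}: we lift it to
the infinite cyclic cover of the punctured tube and push it down to a punctured tube in
$\HH^3$. If $r(y)>\rho$, let $|u|_y$ be the $C^{3,1/2}$ norm of the lift of $u$ to the
ball of radius $\rho/2$ in $T_yN$. If $r(y)\leq\rho$, let it be the $C^{3,1/2}$ norm of
the unwrapping of $\Av u$ on the corresponding ball of $\HH^3$, axis included. Set
$\|u\|=\sup_y|u|_y$. We call $u$ \emph{regular} if it is invariant on $\{r\leq2\rho\}$
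and $\|u\|<\infty$.

For the first order elliptic operators below, the interior Schauder estimates hold in
these norms, with $[u]_y$ as the weak norm. Near $\Sigma$ this is because the operators
commute with $\Av$, and because an $L^2$ solution of a first order equation in the
complement of a line is a solution across it (use logarithmic cutoffs).

Finally, $u$ is \emph{$\delta$-summable} if
$\int|u|^2e^{-2\delta\dist(y_0,\cdot)}<\infty$ for one, hence any, point $y_0$.

\subsection{A majorant for the curvature}

Let $Z$ be the union of $\Sigma$ and of the support of the curvature error. We can
assume that $Z\neq\emptyset$. Let $Y$ be its closed $3$-neighborhood. Let $H_0\leq1$ be
the minimal positive solution of $(1-\Delta)H_0=\one_{\{\dist(\cdot,Z)\leq1\}}$. Take a
cutoff $\chi_0$ with bounded derivatives, supported in $Y$ and equal to $1$ on the
$2$-neighborhood of $Z$, and set $H=\chi_0+(1-\chi_0)H_0$. The Harnack and Schauder
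inequalities give
\begin{equation}\label{eq:H}
0<H\leq1,\qquad H\geq c\ \text{ on }Y,\qquad \Delta H=H\ \text{ off }Y,\qquad
|\nabla H|+|\nabla^2H|\leq CH .
\end{equation}
For $\eta\in[0,1)$ we write $m=H+\eta$.

\subsection{Connections}

Let $\cV$ be $T\No$, regarded as an abstract oriented Euclidean bundle, and let
$E=\cV\otimes\C$. The complex bilinear cross product makes $E$ a bundle of Lie algebras
isomorphic to $\mathfrak{sl}_2(\C)$. By a \emph{connection} we mean a pair
$A=(\nabla,e)$, where $\nabla$ is a metric connection on $\cV$ and $e:T\No\to\cV$ is an
orientation-preserving isomorphism. It acts on $E$ by $d_As=\nabla s+ie\times s$, and
defines the metric $g_A=|e|^2$. Adding a small form $\omega\in\Omega^1(E)$ to $A$ adds
$\operatorname{Re}\omega$ to $\nabla$ and $\operatorname{Im}\omega$ to $e$. The
curvature $F_A\in\Omega^2(E)$ satisfies
$$F_{A+\omega}=F_A+d_A\omega+\tfrac12[\omega,\omega],\qquad d_AF_A=0,\qquad
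d_A^2=[F_A,\cdot\,].$$
Its imaginary part is the torsion, and its real part is the difference between the
curvature of $\nabla$ and constant curvature $-1$. Thus $A$ is flat exactly when $g_A$
is hyperbolic and $\nabla$ is its Levi-Civita connection. The metric $g$ gives a
connection $A_0$ with $|F_{A_0}|_y\leq C\eps H(y)$.

\begin{df}
A connection $A$ is {\bf $\eta$-controlled} if $A-A_0$ is regular,
$\|A-A_0\|\leq\kappa$, and $|F_A|_y\leq\kappa\, m(y)$ for all $y$.
\end{df}

In that case $g_A$ has the same cone angles as $g$, and its sectional curvature is
within $C\kappa m$ of $-1$. By \eqref{eq:H}, its Laplacian satisfies
$|\Delta H-H|\leq C\kappa H$ off $Y$. Once an $\eta$-controlled connection is fixed,
distances, integrals and adjoints refer to $g_A$.

\subsection{The energy inequality}

Let $A$ be $\eta$-controlled and let $D=d_A+d_A^*$, acting on $E$-valued forms. We call
$W^{1,2}_{loc}$ the space of forms which, locally on $N$, are $W^{1,2}$ limits of forms
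vanishing near $\Sigma$. The next lemma is a variant of a result of Weiss \cite{We}.

\begin{lemma}\label{lm:sa}
The operator $D$ is essentially self-adjoint on the forms with compact support in
$\No$. If $u$ and $Du$ are locally square integrable on $N$, then $u\in W^{1,2}_{loc}$.
\end{lemma}

\begin{proof}
Consider first the product of a line by a Euclidean cone of angle $\theta$, and the de
Rham operator $D_e$ twisted by the complexified tangent bundle. This bundle is a sum of
flat line bundles with holonomies $e^{il\theta}$, $l\in\{0,\pm1\}$. Separation of
variables leads to radial systems with solutions $r^p$ and $r^{-p-1}$, where
$\pm p=2\pi j/\theta+l$ and $j\in\Z$. Both are square integrable for $r\,dr$ near $0$
only if $-1<p<0$, which does not happen for $\theta\leq\pi$. By Weyl's limit point
criterion $D_e$ is essentially self-adjoint. Its domain is $W^{1,2}$, since $D_eu$ and
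$\nabla u$ have the same $L^2$ norm.

Near a point of $\Sigma$, patch $A$ with the Euclidean data by an invariant cutoff of
small support, and identify the $L^2$ products. The resulting symmetric operator
differs from $D_e$ by a first order term with small coefficients and a bounded term. By
the Kato--Rellich theorem it has the same two properties. The lemma follows by a
partition of unity and, at infinity, by completeness.
\end{proof}

Take an oriented orthonormal frame $(v_j)$. Let $\epsilon_j$ be exterior multiplication
by the dual coframe, and set
$$c_j=\epsilon_j-\epsilon_j^*,\qquad \hat c_j=\epsilon_j+\epsilon_j^*,\qquad
L_j=iv_j\times,\qquad B=\sum_j\hat c_j\otimes L_j .$$
Then $D=\sum c_j\nabla_j+B+O(\kappa m)$, where $\nabla$ can be taken to be the
Levi-Civita connection and the last term has order zero. The endomorphism $B$ is
self-adjoint, parallel, and anticommutes with each $c_j$. From $\sum L_j^2=2$ and
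$[L_1,L_2]=iL_3$ we get $B^2=2+JB$, where $J=i\hat c_1\hat c_2\hat c_3$ is an involution
commuting with $B$. So the eigenvalues of $B$ are among $\pm1,\pm2$. Put
$D_\eta=D+\eta B$.

\begin{lemma}\label{lm:energy}
If $w>0$ is bounded and Lipschitz and $u,Du\in L^2$, then
\begin{equation}\label{eq:energy}
\int\Big((1+\eta-C\kappa m)\,w-\tfrac12|dw|\Big)|u|^2\leq\int w\,|D_\eta u|\,|u| .
\end{equation}
In particular $D_\eta$ is invertible on $L^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:sa} we can assume that $u$ has compact support in $\No$. The
endomorphisms $B^{-1}c_j$ are self-adjoint, of norm at most $1$, and
$$\operatorname{Re}\langle D_\eta u,B^{-1}u\rangle=(1+\eta+O(\kappa m))|u|^2+
\tfrac12\operatorname{div}\sum_j\langle B^{-1}c_ju,u\rangle\, v_j .$$
Multiply by $w$ and integrate by parts. Taking $w=1$ shows that the norm of
$D_\eta u$ bounds that of $u$, and $D_\eta$ is self-adjoint.
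\end{proof}

In degree $0$ the gap is larger. Expanding $|d_As|^2$ and integrating the cross term by
parts gives
\begin{equation}\label{eq:zero}
d_A^*d_A=\nabla^*\nabla+2+O(\kappa),
\end{equation}
with an error of order zero. The same holds for $d_Ad_A^*$ on $3$-forms, to which the
next lemma also applies, with $d_A$ and $d_A^*$ exchanged.

\begin{lemma}\label{lm:zero}
If $[a],[b]<\infty$, the equation $d_A^*d_As=a+d_A^*b$ has a unique weak solution
$s\in W^{1,2}_{loc}$ with $[s]<\infty$. For every bounded $w>0$ with
$|dw|\leq\frac52w$,
$$\int w(|s|^2+|\nabla s|^2)\leq C\int w(|a|^2+|b|^2),\qquad\text{and}\qquad
[s]+[\nabla s]\leq C([a]+[b]).$$
\end{lemma}

\begin{proof}
Suppose that $\int w|s|^2<\infty$, and test the equation with $ws$ times cutoffs. We have
$$\operatorname{Re}\langle d_As,d_A(ws)\rangle=|d_A(w^{1/2}s)|^2-|dw^{1/2}|^2|s|^2 .$$
Since $(5/4)^2<2$, the first inequality follows from \eqref{eq:zero}. For
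$w=e^{-\frac52\dist(y,\cdot)}$, volume comparison gives $\int w|u|^2\leq C[u]^2V(y)$ for
any $u$. This yields the second inequality and uniqueness. For existence, solve in $L^2$
with truncated data and take a weak limit. The first inequality passes to this limit for
every $w$.
\end{proof}

\section{A volume estimate}\label{se:volume}

\subsection{Main statement}

Let $A$ be $\eta$-controlled with $\eta>0$, and define
$$k(y,y')=\min\big(1,\ e^{-(2+\eta)(\dist(y,y')-1)}\big).$$

\begin{prop}\label{pr:volume}
There is $\Lambda$, depending only on $\mu$, such that
$\int k(y_0,\cdot)\,m\leq\Lambda V(y_0)$ for all $y_0\in\No$.
\end{prop}

Write $\phi=\dist(y_0,\cdot)$. It is locally semi-concave on $\No\setminus\{y_0\}$. So
$\nu=2-\Delta\phi$ is a Radon measure there, and its negative part $\nu^-$ is absolutely
continuous. The positive part $\nu^+$ measures the loss of volume with respect to a
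horospherical flow in $\HH^3$.

Choose $0<a<b$, depending only on $\mu$, so that each point of $Y$ is within distance
$C$ of a ball of radius $c$ contained in
$$W=\{a<\iota<b\}.$$
This is possible by conditions (a) and (c) of Definition \ref{df:almost}. The function
$\iota$ is always that of $g$.

\subsection{Geodesic loops}

\begin{lemma}\label{lm:loops}
There is $R$, depending only on $\mu$, such that for $\kappa$ small enough and almost
every $y\in W$ with $\phi(y)\geq R$,
$$\langle\nabla\iota,\nabla\phi\rangle(y)\geq\tfrac12\tanh a\qquad\text{or}\qquad
\nu^+(B(y,b+1))\geq1/R .$$
\end{lemma}

\begin{proof}
We first check that $r\geq\iota+\sigma$ on $W$, for some $\sigma=\sigma(\mu)>0$. Let
$s=\min(a,\rho)$. If $r(y)<\iota(y)+\sigma$, moving from $y$ towards $\Sigma$ gives a
point where $\iota\geq s$ and $r<s+\sigma$. The geodesic loop around the axis at that
point shows that $\sinh s\leq\cos(\mu/2)\sinh(s+\sigma)$. This is false for small
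$\sigma$.

So each $y\in W$ is the base point of a unit speed $g$-geodesic loop
$\gamma:[0,2\iota(y)]\to\No$ which stays at distance at least $\sigma$ from $\Sigma$. If
$\iota$ is differentiable at $y$, the first variation formula shows that its
$g$-gradient is $\frac12(\gamma'(2\iota)-\gamma'(0))$.

Suppose that the lemma fails along a sequence with $R_n\to\infty$ and $\kappa_n\to0$, at
points $y_n$ where $\iota$ and $\phi_n$ are differentiable. Extend the loops slightly at
both ends, and pull everything back by Fermi coordinates to a fixed neighborhood $U$ of
a segment. The coordinate maps have bounded multiplicity, since $\iota$ is bounded below
near the loops. After extraction the metrics converge in $C^2$ to a hyperbolic metric
$h$, the lengths converge to $2l\geq2a$, and $u_n=\exp(\phi_n-\phi_n(y_n))$ converges
uniformly to a function $u$.

Hessian comparison gives $\Hess u_n\leq(1+o(1))u_ng_{A_n}$, hence $\Hess u\leq uh$.
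Moreover $\Delta u_n=u_n(3-\nu_n)$ and $\nu_n^+(U)\to0$, hence $\Delta u\geq3u$.
Therefore $\Hess u=uh$, and $u$ is smooth. Along the segment $u''=u$, and $u=1$ at both
ends, so that $u'(2l)-u'(0)=2\tanh l$. The $u_n$ are uniformly semi-concave and their
limit is smooth, so their differentials at the two ends converge to those of $u$. It
follows that $\langle\nabla\iota,\nabla\phi_n\rangle(y_n)\to\tanh l\geq\tanh a$, a
contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{pr:volume}}

Let $\zeta$ be a cutoff equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For
$T>1$ put
$$k_T=\zeta(\phi)\,e^{-(2+\eta)\phi-(\phi-T)^+},\qquad\beta=\eta+\one_{\{\phi>T\}},
\qquad V=V(y_0).$$
The function $k_T$ is integrable. It is enough to bound $I=\int k_Tm$ by $CV$,
independently of $T$. We have
\begin{equation}\label{eq:div}
\operatorname{div}(k_T\nabla\phi)=-k_T\,\nu-\beta k_T+O(\one_{B(y_0,1)}).
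\end{equation}

\paragraph{The negative part.}
We argue as in the integral curvature estimates of \cite{PW}. Along a minimizing ray
from $y_0$, let $j$ be the Jacobian of the exponential map and let
$v=(\Delta\phi-2)^+$. For $\phi\geq1$ we have $v\leq1$ and $k_T'\leq-2k_T$. Where $v>0$
we have $j'=(2+v)j$, and the Riccati inequality reads $v'\leq-2v-v^2/2+C\kappa m$. Hence
$$(vjk_T)'\leq(-2v+v^2/2+C\kappa m)\,jk_T\leq(-v+C\kappa m)\,jk_T .$$
Integrate from $\phi=1$ to the cut locus, and then over the rays. The unit sphere has
area at most $CV$, and $v\leq C$ for $\phi\geq\frac12$. So
$\int k_T\,d\nu^-\leq CV+C\kappa I$.

\paragraph{The total variation.}
We can integrate \eqref{eq:div} by parts, because $k_T\nabla\phi$ is bounded and
integrable and $\Sigma$ has codimension $2$. We obtain
\begin{equation}\label{eq:M}
M:=V+\int k_T\,d|\nu|+\int\beta k_T\leq CV+C\kappa I ,
\end{equation}
and, for any bounded Lipschitz function $f$,
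\begin{equation}\label{eq:flux}
\Big|\int k_T\langle\nabla f,\nabla\phi\rangle\Big|\leq CM\sup|f| .
\end{equation}

\paragraph{The integral over $Y$.}
Multiply the alternative of Lemma \ref{lm:loops} by $k_T$ and integrate over $W$. The
ball $B(y_0,R+b+2)$ contributes at most $CV$. Outside it, $k_T$ varies by a bounded
factor on each ball of radius $b+1$. Fubini's theorem then gives
$$c\int_Wk_T\leq\int_Wk_T\langle\nabla\iota,\nabla\phi\rangle+C\int k_T\,d\nu^++CV .$$
Apply \eqref{eq:flux} to $f=\max(a,\min(\iota,b))$, whose gradient is
$\one_W\nabla\iota$ almost everywhere. We find $\int_Wk_T\leq CM$. By the choice of $W$,
also $\int_Yk_T\leq CM$.

\paragraph{Conclusion.}
We have $\Delta H\geq H/2-C\one_Y$. By \eqref{eq:flux} with $f=H$,
$$\int k_T\Delta H=\int(2+\beta)\,k_T\langle\nabla\phi,\nabla H\rangle+O(V)\leq CM .$$
So $\int k_TH\leq CM$. Since $\eta\leq\beta$, this gives $I\leq CM\leq CV+C\kappa I$ by
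\eqref{eq:M}. For small $\kappa$ we conclude that $I\leq CV$. \qed

\section{Deforming an almost hyperbolic metric}\label{se:deform}

\subsection{Main statement}

\begin{prop}\label{pr:linear}
Let $A$ be $\eta$-controlled, with $\eta>0$. Let $f=F_{A'}$, where $A'-A_0$ is regular,
$\|A'-A_0\|\leq\kappa$, and $|f|_y\leq\tau H(y)$ for all $y$. There is a regular
$1$-form $\tilde\omega$ such that
$$\|\tilde\omega\|\leq C\tau,\qquad
|d_A\tilde\omega+f|_y\leq C\tau\,(\kappa H(y)+\eta).$$
\end{prop}

We first solve $D_\eta u=-f$. We then show that the degree $3$ part of $u$ is small, and
finally modify the degree $1$ part near $\Sigma$.

\subsection{A bounded solution}

Fix $y_0\in\No$. We build a weight by an iteration in the manner of Rubio de Francia:
$$w_0=k(y_0,\cdot),\qquad
w_{j+1}=\frac1{2\Lambda}\int k(y,\cdot)\,\frac{m(y)w_j(y)}{V(y)}\,dy,\qquad
w=\sum_{j\geq0}w_j .$$
Proposition \ref{pr:volume} gives $\int mw_{j+1}\leq\frac12\int mw_j$, hence
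\begin{equation}\label{eq:mass}
\int mw\leq2\Lambda V(y_0).
\end{equation}
Each function $k(y,\cdot)$ satisfies $|dk|\leq(2+\eta)k$, and equals $1$ on $B(y,1)$. So
$w$ is finite and locally Lipschitz, and at almost every point $y$
\begin{equation}\label{eq:slack}
(1+\eta)w-\tfrac12|dw|\ \geq\ \one_{B(y_0,1)}+\frac1{2\Lambda}\int_{B(y,1)}\frac{mw}{V}
\ \geq\ \one_{B(y_0,1)}+c\,mw .
\end{equation}
The last step uses that $m$, $w$ and $V$ vary by bounded factors on unit balls. We can
take $c\leq\frac12$. The bounded weights $\min(w,n)$, $n\geq1$, then satisfy
\eqref{eq:slack} with the right-hand side halved.

Truncate $f$ to a large ball, and let $u$ be the $L^2$ solution of $D_\eta u=-f$. It has
odd degree. Apply \eqref{eq:energy} with the weight $\min(w,n)$. For small $\kappa$, the
term $C\kappa m$ is absorbed by \eqref{eq:slack}. Since
$|f||u|\leq\tau m|u|\leq c'm|u|^2+\tau^2m/4c'$ for any $c'>0$, we obtain from
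\eqref{eq:mass}
$$\int_{B(y_0,1)}|u|^2\leq C\tau^2\int mw\leq C\tau^2V(y_0).$$
Now remove the truncation by taking a weak limit, and use the Schauder estimates. We get
a solution $u=\omega+\psi\in W^{1,2}_{loc}$ of $D_\eta u=-f$, with $\omega$ of degree
$1$ and $\psi$ of degree $3$, such that
\begin{equation}\label{eq:u}
[u]+\|u\|\leq C\tau .
\end{equation}

\subsection{The Bianchi identity}

Let $\xi=d_A\omega+f$. The degree $2$ part of the equation is
$\xi=-d_A^*\psi-\eta(Bu)_2$. Since $d_{A'}f=0$,
\begin{equation}\label{eq:xi}
d_A\xi=[F_A,\omega]+[A-A',f],\qquad
d_A^*\xi=-(d_A^*)^2\psi-\eta\,d_A^*(Bu)_2 .
\end{equation}
The operator $(d_A^*)^2$ is the adjoint of $[F_A,\cdot\,]$. By \eqref{eq:u}, both
right-hand sides have local $C^{2,1/2}$ norms at most $C\tau(\kappa H+\eta)$. Near
$\Sigma$ this is meant after averaging.

The form $\psi$ solves $d_Ad_A^*\psi=-d_A\xi-\eta\,d_A(Bu)_2$. Lemma \ref{lm:zero} gives
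\begin{equation}\label{eq:psi}
[\psi]+[\nabla\psi]\leq C\tau(\kappa+\eta).
\end{equation}
So $|\psi|\leq C\tau(\kappa+\eta)$ away from $\Sigma$, and in particular on
$\partial Y$. Off $Y$, equation \eqref{eq:zero} and Kato's inequality give
$$\Delta|\psi|\geq(2-C\kappa)|\psi|-C\tau(\kappa H+\eta).$$
Let $h=C_1\tau(\kappa H+\eta)$. We have $\Delta h\leq(1+C\kappa)h$ off $Y$. If $C_1$ is
large, the function $v=|\psi|-h$ is therefore non-positive on $\partial Y$, and satisfies
$\Delta v\geq v$ off $Y$ wherever it is positive. It is bounded above, so $v\leq0$ off
$Y$ by the Omori--Yau maximum principle.

We now use the interior gradient estimate far from $Y$, and \eqref{eq:psi} near $Y$.
They show that $[\xi]_y\leq C\tau(\kappa H(y)+\eta)$ for all $y$. The Schauder estimates
for \eqref{eq:xi} then give
\begin{equation}\label{eq:xibound}
|\xi|_y\leq C\tau(\kappa H(y)+\eta).
\end{equation}

\subsection{Averaging near the singular locus}\label{ssc:average}

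On the tube $\{r<4\rho\}$ the differential $d=d_{A_0}$ is flat. Let $\mathcal L$ be the
Lie derivative along $\da$ and let $i_\alpha$ be contraction with $\da$. Cartan's formula
takes the form
\begin{equation}\label{eq:cartan}
d\,i_\alpha+i_\alpha d=\mathcal L+\ad X,\qquad X=\tfrac12\operatorname{curl}\da+i\,\da .
\end{equation}
The section $X$ is parallel, and $\ad X$ has eigenvalues $0,\pm i$. On the non-constant
Fourier modes $\mathcal L$ has eigenvalues $2\pi ij/\theta$, $j\neq0$, of modulus greater
than $2$. So $\mathcal L+\ad X$ is invertible on the forms of average zero, and its
inverse is given by a bounded kernel along the circles. Put
$$Q=(\mathcal L+\ad X)^{-1}\,i_\alpha\,(1-\Av),\qquad\text{so that}\qquad dQ+Qd=1-\Av .$$
Let $\chi(r)$ be a cutoff equal to $1$ for $r\leq2\rho$ and to $0$ for $r\geq3\rho$, and
define
$$\Pi=1-d\,\chi Q-\chi Q\,d=1-\chi(1-\Av)-d\chi\wedge Q .$$
This operator commutes with $d$, equals $\Av$ on $\{r\leq2\rho\}$, and is the identity on
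$\{r\geq3\rho\}$. The second expression shows that it loses no derivative.

\begin{proof}[Proof of Proposition \ref{pr:linear}]
Set $\tilde\omega=\Pi\omega-\chi Qf$. Since $Qf=0$ on $\{r\leq2\rho\}$, this form is
regular, and $\|\tilde\omega\|\leq C\tau$. Write $a=A-A_0$. From
$d\omega=\xi-f-[a,\omega]$ and $f=\Pi f+d(\chi Qf)+\chi Q\,df$ we get
$$d_A\tilde\omega+f=\Pi\xi+\big([a,\tilde\omega]-\Pi[a,\omega]\big)+\chi Q\,df .$$
The first term is bounded by \eqref{eq:xibound}. The other two vanish for $r\geq3\rho$.
Their norms are at most $C\kappa\tau$, because $df=-[A'-A_0,f]$. Since $H\geq c$ on the
tube, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{tm:stability}}

We prove a more precise statement.

\begin{prop}\label{pr:flat}
If $\eps$ is small in terms of $\mu$, there is a flat connection $A$ with $A-A_0$ regular
and $\|A-A_0\|\leq C\eps$. If moreover $\one_Y$ is $\delta$-summable for some $\delta<1$,
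and $\eps$ is small in terms of $\mu$ and $\delta$, then $A-A_0$ can be chosen
$\delta$-summable.
\end{prop}

\begin{proof}
Fix a small $\kappa$, and take $\eps$ much smaller than $\kappa$. We construct
connections $A_n$, with $A_n-A_0$ regular, such that
$$|F_{A_n}|_y\leq\tau_nH(y),\qquad\|A_{n+1}-A_n\|\leq C\tau_n,\qquad
\tau_n=2^{-n}\tau_0,\quad\tau_0=C\eps .$$
Given $A_n$, set $f=F_{A_n}$, take an integer $p\geq2$, and let $\eta=1/p$. Define
$\hat A_0=A_n$ and $\hat A_{j+1}=\hat A_j+\eta\,\tilde\omega_j$, where $\tilde\omega_j$
is given by Proposition \ref{pr:linear} for $\hat A_j$ and $f$. Then
$$F_{\hat A_{j+1}}=F_{\hat A_j}-\eta f+\eta\,(d_{\hat A_j}\tilde\omega_j+f)
+\tfrac12\eta^2[\tilde\omega_j,\tilde\omega_j].$$
By induction on $j\leq p$,
$$\|\hat A_j-A_n\|\leq j\eta\,C\tau_n,\qquad
|F_{\hat A_j}-(1-j\eta)f|_y\leq j\eta\,C\tau_n(\kappa H(y)+\eta).$$
As $\eps$ is much smaller than $\kappa$, these bounds show that each $\hat A_j$ is
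$\eta$-controlled, so the induction can continue. Let $p\to\infty$. By the
Arzel\`a--Ascoli theorem a subsequence of the endpoints $\hat A_p$ converges locally in
$C^3$ to a connection $A_{n+1}$. It satisfies
$|F_{A_{n+1}}|_y\leq C\kappa\tau_nH(y)\leq\tau_{n+1}H(y)$. The $A_n$ converge to the
required flat connection.

For the second statement let $w=e^{-2\delta\dist(y_0,\cdot)}$. Testing the equation of
$H_0$ as in Lemma \ref{lm:zero}, and using $\delta<1$, shows that $\int wH^2<\infty$. If
$\kappa$ is small in terms of $1-\delta$, inequality \eqref{eq:energy} gives
$\int w|u|^2\leq C_\delta\tau^2\int wH^2$ for the solution $u$ constructed above. The
form $\tilde\omega$ equals $\omega$ off $Y$ and is bounded by $C\tau$ on $Y$. So the norm
of each $\tilde\omega_j$ in $L^2(w)$ is at most $\tau_n$ times a constant independent of
$n,p,j$. We conclude by summing and by Fatou's lemma.
\end{proof}

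The metric $g'=g_A$ is hyperbolic on $\No$, and complete on $N$ because it is
bilipschitz to $g$. Near $\Sigma$ its unwrapping is a hyperbolic metric, regular across
the axis and invariant under rotations. So $g'$ is modeled on $\HH^3_\theta$, with the
same angle as $g$. This proves Theorem \ref{tm:stability}.

\section{Changing the cone angles}\label{se:angles}

In this section and the next, all manifolds with particles are without turnover and have
angles in $[\mu,\pi-\mu]$.

\subsection{The distance between the particles}

The following lemma plays the role of the estimate in \cite[Section 2.4]{LS}.

\begin{lemma}\label{lm:tube}
There is $\rho_1\in(0,1)$, depending only on $\mu$, such that every singular point is the
center of a standard ball of radius $\rho_1$.
\end{lemma}

\begin{proof}
Otherwise there are singular points $y_n\in N_n$ at which the maximal radius of a
standard ball tends to $0$. Rescale to make this radius $1$. By the compactness theorem
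of \cite[Chapter 3]{BP}, a subsequence converges, in the pointed bilipschitz topology of
pairs, to a complete Euclidean cone-manifold. The limit is orientable and non-compact,
and its singular locus is a non-empty 1-manifold with angles less than $\pi$. By the
classification of such manifolds \cite{BP,BLP}, it is one of the following:
\begin{itemize}
\item the product of a line by a cone,
\item a quotient of this product by a screw motion,
\item the product of a line by a sphere with three cone points.
\end{itemize}
In the first case a large ball about $y_n$ develops into the rescaled model
$\HH^3_\theta$ by a map close to the identity, so there is a standard ball of radius $2$.
In the second case $N_n$ has a closed singular curve, and in the third it contains a
turnover. All three are excluded.
\end{proof}

\subsection{Small changes of the angles}

Let $A$ be the flat connection of $N$, and let $t=(t_i)$ assign a small number to each
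particle, with $|t|=\sup|t_i|$. Fix a cutoff $\chi_1(r)$ equal to $1$ for
$r\leq\rho_1/4$ and to $0$ for $r\geq\rho_1/3$. Around the $i$-th particle, set
$$A[t]=A+t_i\,\chi_1(r)\,d\alpha\otimes X,$$
with $X$ as in \eqref{eq:cartan}, and let $A[t]=A$ elsewhere. This connection depends
only on $A$ and $t$. It is flat where $\chi_1$ is locally constant, and its metric is
$$\hat g=dr^2+(1+t_i\chi_1)^2\sinh^2r\,d\alpha^2+\cosh^2r\,dz^2 .$$
Define $t'$ by $(1+t_i)(1+t_i')=1$.

\begin{lemma}\label{lm:step}
Suppose that $|t|$ is small in terms of $\mu$, and that all $(1+t_i)\theta_i$ are in
$[\mu,\pi-\mu]$. There is a flat connection $A'$ on $\No$, defining a manifold with
particles of angles $(1+t_i)\theta_i$, such that:
\begin{enumerate}
\item $g_A$ and $g_{A'}$ are $(1+C|t|)$-bilipschitz,
\item $A=A'[t']+a$, with $\sup|a|\leq C|t|$.
\end{enumerate}
If $\delta_0<\delta<1$, if $\one_{\{r\leq5\}}$ is $\delta_0$-summable, and if $|t|$ is
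small in terms of $\mu,\delta_0,\delta$, we can also require $a$ and $g_{A'}-g_A$ to be
$\delta$-summable.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:tube}, $\hat g$ is $(\mu',C|t|)$-almost hyperbolic for some
$\mu'=\mu'(\mu)$, and its set $Y$ is contained in $\{r\leq5\}$. Its connection agrees
with $A[t]$, except for a term $O(|t|)$ on the support of $d\chi_1$. Proposition
\ref{pr:flat} gives a flat connection $A'=A[t]+b$ with $|b|\leq C|t|$. Point (1)
follows. So does the last statement, once (2) is known, since distances change by a
factor $1+O(|t|)$. Point (2) is clear at a definite distance from $\Sigma$.

Near a particle, $A'$ is invariant under the same rotations as $A$. By
\eqref{eq:cartan}, the parallel section which they define for $A'$ is
$X'=(1+t_i)X+b(\da)$. The angular form of $g'=g_{A'}$ is
$d\alpha'=g'(\da,\cdot)/g'(\da,\da)$. Since $t_i'(1+t_i)=-t_i$,
$$A'[t']-A=b+t_i\,(d\alpha-d\alpha')\otimes X+t_i'\,d\alpha'\otimes b(\da).$$
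The last term is bounded by $C|b|$, because $|d\alpha'|\leq C/r$ and $|\da|\leq Cr$. The
unwrapping of $g'$ is $C^1$-bounded and invariant under rotations. Hence
$g'(\da,v)=O(r^2)$ for every unit vector $v$ in the span of $\partial_r,\partial_z$. So
$d\alpha-d\alpha'$ is bounded, and (2) follows.
\end{proof}

Given initial angles $\theta_i$ and final angles $\theta_i'$, we apply this lemma $p$
times, with $1+t_i=(\theta_i'/\theta_i)^{1/p}$ and $p$ large. We obtain a \emph{chain}
$N=N_0,N_1,\dots,N_p$ of hyperbolic metrics on the pair $(N,\Sigma)$. The constants are
the same at each step, since Lemma \ref{lm:tube} applies to each $N_j$. We have
$|t|\leq C/p$, so any two terms of the chain are $K$-bilipschitz, with
$K=\sup_p(1+C/p)^p$. This proves the first part of Theorem \ref{tm:angles}.

\subsection{The growth of the singular locus}

If all angles are $2\pi/q$, a manifold with particles is an orbifold $\HH^3/\Gamma$. If
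it is of finite type, $\Gamma$ is finitely generated.

\begin{lemma}\label{lm:growth}
Let $O=\HH^3/\Gamma$ be such an orbifold, of finite type, and let $K'\geq1$. There is
$\delta_0<1$ such that $\one_{\{r\leq5\}}$ is $\delta_0$-summable in every manifold with
particles $N$ which is $K'$-bilipschitz to $O$ as a pair.
\end{lemma}

\begin{proof}
Here the constants depend on $O$ and $K'$. Let $\mathcal C\subset\HH^3$ be the union of
the rotation axes and of the convex hull of the limit set. (If $\Gamma$ is elementary,
the assumptions on $\Sigma$ force it to be finite cyclic, and $\mathcal C$ is one axis.)
There are finitely many orbits of axes, so $\mathcal C$ is quasi-convex. A torsion-free
subgroup of finite index is tame \cite{Ag,CG}, and the injectivity radius of a tame
hyperbolic manifold is bounded above on its convex core \cite{Ca}. So each point of
$\mathcal C$ is moved a bounded distance by a non-trivial element of $\Gamma$.

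Take $y_0\in\No$ with $r(y_0)\leq1$. A minimizing segment from $y_0$ to a point of
$\{r\leq5\}$ maps to a path in $O$ which lifts to a quasi-geodesic of $\HH^3$. By the
Morse lemma, the lift stays at bounded distance from $\mathcal C$. Hence there is $R$
such that no point of such a segment is the center of an embedded non-singular ball of
radius $R$.

Let $\cD\subset\HH^3$ be the Dirichlet domain of $N$ at $y_0$. It is convex because the
angles are less than $\pi$ \cite{BP,CHK}. Let $\cY\subset\cD$ be the union of the
segments just considered. Let $\cY_n\subset S^2$ be the set of directions of the points
of $\cY$ at distance $n$ from the center. These sets decrease with $n$. Each point of
$\cY$ is within distance $R$ of $\partial\cD$, hence, by convexity, within distance
$R+2$ of the center of a unit ball disjoint from $\cD$. The rays through this ball leave
$\cD$ and do not return. So, for large $n$, each point of $\cY_n$ is within $Ce^{-n}$ of
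a disk of radius $ce^{-n}$ disjoint from $\cY_{n+n_1}$, where $n_1$ is a constant.

Let $U_n$ be the $(C+2c)e^{-n}$-neighborhood of $\cY_n$. The concentric disks of half the
radius lie in $U_n\setminus U_{n+n_2}$, for a constant $n_2$. By the Vitali covering
lemma they occupy a definite proportion of $U_n$. So the area of $\cY_n$ is at most
$Ce^{-c'n}$ for some $c'\in(0,2)$. The part of $\cY$ between the distances $n$ and $n+1$
then has volume at most $Ce^{(2-c')n}$, and any $\delta_0\in(1-c'/2,1)$ works.
\end{proof}

\subsection{The conformal structure at infinity}\label{ssc:conformal}

The completion $\hat N$ of the universal cover of $\No$ is a CAT$(-1)$ space. Let
$\Omega$ be the set of points of its ideal boundary which are not limits of singular
points. Each of them has a neighborhood in $\hat N$ isometric to a half-space of $\HH^3$.
The group $\pi_1(\No)$ acts freely and properly on $\Omega$, and the quotient Riemann
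surface is the \emph{conformal boundary} of $N$. The endpoints of the particles appear on
it as punctures. For an orbifold $\HH^3/\Gamma$, it is the quotient of the domain of
discontinuity with the elliptic fixed points removed.

A bilipschitz homeomorphism of pairs lifts to the spaces $\hat N$, extends to their ideal
boundaries, and induces a quasiconformal map between the conformal boundaries. It is
\emph{conformal at infinity} if that map is conformal.

\begin{lemma}\label{lm:conformal}
Let $g,g'$ be bilipschitz hyperbolic metrics with particles on $(N,\Sigma)$. If $g'-g$ is
$1$-summable, the identity is conformal at infinity.
\end{lemma}

\begin{proof}
Near a point of $\Omega$ and near its image, use upper half-space coordinates
$(z,h)\in\C\times\R_{>0}$ for the two metrics. The identity becomes a map $\Phi$ defined
on a half-ball and bilipschitz for the hyperbolic metric. The hypothesis gives
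$\int|g'-g|^2\,h^{-1}\,dh\,|dz|^2<\infty$ on a smaller half-ball. By Fubini's theorem,
for almost every $z_0$ the function $|g'-g|^2$ has finite hyperbolic integral over each
truncated cone with vertex $z_0$. We can also assume that the boundary map has an
invertible derivative at $z_0$.

Rescale $\Phi$ by dilations centered at $z_0$ and $\Phi(z_0)$. A subsequence converges to
a bilipschitz map of $\HH^3$ whose boundary map is this derivative. The distortion of the
rescaled maps tends to $0$ in $L^2_{loc}$, so the limit and its inverse are
$1$-Lipschitz. The derivative is therefore conformal. A quasiconformal map with this
property almost everywhere is conformal.
\end{proof}

\subsection{Proof of Theorem \ref{tm:angles}}\label{ssc:chains}

Let $N$ be of finite type. By the first part of the theorem it is $K$-bilipschitz to an
orbifold $O$ with all angles $\pi/2$. Every term of every chain starting at $N$ is then
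$K^2$-bilipschitz to $O$. Lemma \ref{lm:growth} gives one exponent $\delta_0<1$ valid for
all of them. Fix $\delta\in(\delta_0,1)$. If $p$ is large enough, we can build the chain
so that the last statement of Lemma \ref{lm:step} holds at every step. Each step is then
conformal at infinity by Lemma \ref{lm:conformal}. \qed

\section{Rigidity}\label{se:rigidity}

\subsection{Main statement}

Theorem \ref{tm:rigidity} follows from a local version with a uniform constant.

\begin{prop}\label{pr:gap}
For $\mu\in(0,1)$ and $\delta<1$ there is $\kappa>0$ as follows. Let $A$ and $A^*=A+a$ be
flat connections defining hyperbolic metrics with particles on $(N,\Sigma)$. If
$\sup|a|\leq\kappa$ and $a$ is $\delta$-summable, there is an isometry
$(N,g_A)\to(N,g_{A^*})$ whose restriction to $\No$ is homotopic to the identity.
\end{prop}

By Lemma \ref{lm:tube}, Section \ref{se:complex} applies to $A$, with $\eta=0$ and no
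error terms. We write $d=d_A$. Let $w$ be a multiple of $e^{-2\delta\dist(y_0,\cdot)}$,
chosen so that $\int w|a|^2\leq\kappa^2$. Let $\cB=L^\infty\cap L^2(w)$, with the sum of
the two norms. Pointwise products are continuous on $\cB$.

\subsection{A gauge condition}

\begin{lemma}\label{lm:moser}
If $[u]<\infty$ and $Du$ is bounded, then $\sup|u|\leq C([u]+\sup|Du|)$.
\end{lemma}

\begin{proof}
Away from $\Sigma$ this is the interior $W^{1,4}$ estimate for the lift of $u$. Near
$\Sigma$, Lemma \ref{lm:sa} shows that $u\in W^{1,2}_{loc}$. By the Weitzenb\"ock formula,
$\nabla^*\nabla u=\sum c_j\nabla_j(Du-Bu)+O(|u|)$ weakly. A standard ball is uniformly
bilipschitz to a Euclidean ball, so it satisfies the Sobolev inequality. Moser's
iteration, with the test forms $\chi^2\min(|u|,n)^pu$ for cutoffs $\chi$, gives the bound.
\end{proof}

For a $1$-form $b$ with $b,db\in\cB$, let $s=\cG b$ be the solution of $d^*ds=d^*b$ given
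by Lemma \ref{lm:zero}. That lemma bounds $[s]$ and $[ds]$, as well as the norms of $s$
and $ds$ in $L^2(w)$. We have $D(b-ds)=db$ and $Ds=ds$. Two applications of Lemma
\ref{lm:moser} give
\begin{equation}\label{eq:G}
\|s\|_\cB+\|ds\|_\cB\leq C(\|b\|_\cB+\|db\|_\cB).
\end{equation}

\begin{lemma}\label{lm:gauge}
There is a Lipschitz section $s$ of $E$, with $|s|\leq C\kappa$, such that the gauge
transformation $\exp(\ad s)$ takes $A^*$ to $A+b$, where $d^*b=0$ and
$\|b\|_\cB\leq C\kappa$.
\end{lemma}

\begin{proof}
The transformed connection is $A+a^s$, with
$$a^s=e^{-\ad s}\,a+\frac{1-e^{-\ad s}}{\ad s}\,ds .$$
It is flat, so $\Theta(s)=a^s-ds$ satisfies $d\Theta(s)=-\frac12[a^s,a^s]$. Consider the
ball of radius $C_1\kappa$ for the norm $\|s\|_\cB+\|ds\|_\cB$. On this ball, both
$\Theta$ and $d\Theta$ have Lipschitz constants $O(\kappa)$ as maps to $\cB$, and at
$s=0$ their norms are at most $C\kappa$. By \eqref{eq:G}, for $C_1$ large and then
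$\kappa$ small, $s\mapsto-\cG\Theta(s)$ is a contraction of the ball. Its fixed point
satisfies $d^*a^s=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:gap}]
The form $b$ of Lemma \ref{lm:gauge} solves $Db=-\frac12[b,b]$. Apply \eqref{eq:energy}
to $b$ times cutoffs exhausting $N$. Since $b\in L^2(w)$, we obtain
$$(1-\delta)\int w|b|^2\leq C\kappa\int w|b|^2 .$$
So $b=0$ for small $\kappa$. Thus the two metrics have developing maps $\mathrm{dev}$ and
$\mathrm{dev}^*$ with the same holonomy, at distance at most $C\kappa$ from each other.

For $y$ in the universal cover of $\No$ with $r(y)>\rho_1/10$, there is a unique nearby
point $\Psi(y)$ with $\mathrm{dev}^*(\Psi(y))=\mathrm{dev}(y)$. This defines an
equivariant local isometry, which descends to $\{r>\rho_1/10\}$. Near a particle, and for
both metrics, the distance to $\Sigma$ is the distance from the developed point to the
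axis of the holonomy of the meridian, which is a non-trivial rotation. So $\Psi$
preserves the distance to $\Sigma$ on a collar of the tube. In cylindrical coordinates it
is then a translation in $(\alpha,z)$, and it extends across the tube. We obtain a local
isometry between complete cone-manifolds, hence a covering. On $\No$ it is homotopic to
the identity, so it is an isometry.
\end{proof}

\subsection{Proof of Theorem \ref{tm:rigidity}}

Choose $\mu$ such that $2\pi/q$ and all the angles lie in $[\mu,\pi-\mu]$. Take chains
$(N_j)$ and $(N_j^*)$ as in Section \ref{ssc:chains}, with the same large length $p$,
from $N$ and $N^*$ to orbifolds with all angles $2\pi/q$. We can use the same exponent
$\delta<1$ for both, and it does not depend on $p$.

The map $\Phi:N_p\to N_p^*$ is bilipschitz and conformal at infinity. It induces a
quasiconformal conjugacy between two finitely generated Kleinian groups which is
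conformal on the domain of discontinuity. By Sullivan's theorem \cite{Su}, such a
conjugacy is a M\"obius map. So there is an isometry $N_p\to N_p^*$ inducing the same
isomorphism of orbifold groups as $\Phi$. It matches the particles in the same way as
$\Phi$, since they correspond to the conjugacy classes of maximal finite subgroups.

We now go back along the chains. Suppose that $N_{j+1}$ and $N_{j+1}^*$ have been
identified by an isometry matching the particles in this way, and let $A'$ be their flat
connection. By Lemma \ref{lm:step}, the connections of $N_j$ and $N_j^*$ are $A'[t']+a$
and $A'[t']+a^*$, with the same $t'$. Their difference $a^*-a$ is bounded by $C/p$. The
two metrics are $(1+C/p)$-bilipschitz, so this difference is
$\frac{1+\delta}2$-summable in $N_j$ if $p$ is large. For large $p$, Proposition
\ref{pr:gap} therefore provides an isometry $N_j\to N_j^*$ in the same homotopy class.
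After $p$ steps we obtain the required isometry $N\to N^*$. \qed

\section{The end invariants}\label{se:ends}

We now prove Theorem \ref{tm:elt}. Let $\Gamma_q$ be the quotient of
$\pi_1(S\setminus x)$ by the $q$-th powers of the peripheral loops. It is a cocompact
Fuchsian group, and $\pi_1(\bar S)$ is a normal subgroup with finite quotient $G$.

We use the following facts on Kleinian representations of the closed surface group
$\pi_1(\bar S)$. The quotient manifold is homeomorphic to $\bar S\times\R$ and has an
admissible pair of end invariants \cite{Bo}. This pair determines the representation up
to conjugacy in $\mathrm{PSL}_2(\C)$ \cite{BCM}. Every admissible pair occurs \cite{Oh}.

\subsection{The invariants are well defined}

Let $N\in\cK_\theta$. Theorem \ref{tm:angles} gives an orbifold $O$ with angles $2\pi/q$,
and a bilipschitz homeomorphism $N\to O$ which is conformal at infinity. It lifts to a
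$G$-equivariant bilipschitz map from $\bar N$ to a hyperbolic manifold $\bar O$. The
conditions defining the multicurves and the laminations are invariant under bilipschitz
maps, and the conformal boundaries agree once the endpoints of the particles are filled
in. So $\bar N$ has well defined end invariants, equal to those of $\bar O$.

They are $G$-invariant. Realize their curves and laminations geodesically for an
invariant hyperbolic metric on $\bar S$. They avoid the branch points, since $q\geq3$,
and so they descend to an admissible pair on $(S,x)$. This pair depends only on the
homotopy relation defined by $\Gamma_q$, and not on the cover. If $q$ divides $q'$, a
homotopy for $\Gamma_{q'}$ is also a homotopy for $\Gamma_q$. Each curve, lamination and
conformal piece found with $q'$ is then also found with $q$. As these pieces account for
all of $S$, the two pairs coincide.

\subsection{Uniqueness}

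Suppose that $N,N^*\in\cK_\theta$ have the same end invariants, and let $O,O^*$ be the
associated orbifolds. Their holonomy representations of $\Gamma_q$ agree, after
conjugation, on $\pi_1(\bar S)$ by \cite{BCM}. This subgroup is normal and its image has
trivial centralizer, so they agree on $\Gamma_q$. Hence there is an isometry $O\to O^*$
inducing the identity of $\Gamma_q$.

The composition $N\to O\to O^*\to N^*$ satisfies the hypotheses of Theorem
\ref{tm:rigidity}. We obtain an isometry $N\to N^*$ inducing an inner automorphism of
$\Gamma_q$. Its action on $\pi_1(S\setminus x)$ preserves the peripheral classes, so it is
given by a mapping class of $(S,x)$. The mapping class group injects into
$\mathrm{Out}(\Gamma_q)$ \cite{MH}. So this class is trivial, and $N=N^*$ in $\cK_\theta$.

\subsection{Existence}

An admissible pair on $(S,x)$ lifts to a $G$-invariant admissible pair on $\bar S$, which
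is realized by a Kleinian representation of $\pi_1(\bar S)$. Precomposing with conjugation
by an element of $\Gamma_q$ does not change the end invariants. By \cite{BCM}, it amounts
to conjugation by a unique element of $\mathrm{PSL}_2(\C)$. So the representation extends
to $\Gamma_q$, and $G$ acts by isometries on the quotient manifold
$\bar O\cong\bar S\times\R$, preserving each end.

We check that this action is a product. In any neighborhood of an end, choose a compact
irreducible invariant submanifold containing a level surface and homotopies between its
translates. Give it an invariant metric with convex boundary. By \cite{FHS}, a least area
surface homotopic to the level surface is embedded, and its translates are disjoint or
equal. They separate the two ends, so $G$ preserves a linear order on them, and therefore
fixes each. Thus $\bar O$ is cut by invariant surfaces into copies of
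$\bar S\times[0,1]$. By \cite[Theorem 8.1]{MSc}, a finite group action on such a piece is
conjugate to a product action.

Hence $\bar O/G$ is the product of a line by a 2-orbifold with group $\Gamma_q$. An
isomorphism of cocompact Fuchsian groups is induced by a homeomorphism of the orbifolds
\cite{MH}. So $\bar O/G$ defines an element of $\cK_{(2\pi/q,\dots,2\pi/q)}$ with the
given end invariants. Theorem \ref{tm:angles} changes its angles to $\theta$ without
changing these invariants. This completes the proof of Theorem \ref{tm:elt}. \qed

\section{Some questions and remarks}\label{se:questions}

\subsection{Other topological types}

Theorems \ref{tm:angles} and \ref{tm:rigidity} apply to every manifold of finite type
without turnover. A finite branched cover of such a manifold is therefore bilipschitz,
and conformally equivalent at infinity, to a hyperbolic manifold with finitely generated
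fundamental group, whose end invariants it inherits. The uniqueness argument of Section
\ref{se:ends} uses nothing else. It shows that the manifold is determined by its
topological type, its angles and these invariants whenever the non-singular ending
lamination theorem applies to the cover. The case of incompressible ends is contained in
\cite{BCM}.

\subsection{Some questions}

Our results do not cover turnovers, closed singular curves in the change of angles, or
angles equal to or larger than $\pi$. Above $\pi$, Lemma \ref{lm:sa} fails and nothing in
our argument keeps the particles apart.

\begin{question}
Is a manifold with particles of angles less than $2\pi$ determined by its angles and its
end invariants?
\end{question}

Dular and Schlenker proved that a non-singular convex co-compact manifold is determined by
the induced metric on the boundary of its convex core \cite{DS2} and, outside the Fuchsian
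case, by its bending lamination \cite{DS1}. The corresponding questions with particles,
also raised in \cite{LS}, are not addressed here.

\begin{question}
Can the angles be changed by a uniformly bilipschitz deformation which fixes the bending
lamination, or the conformal class of the boundary of the convex core, instead of the
conformal structure at infinity?
\end{question}

\end{document}
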